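# Belief propagation, boundary irrelevance and the solution of planted 3-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of finding a satisfying assignment of a random 3-CNF formula with $n$ variables, about $\alpha n$ clauses and a planted solution. Polynomial time algorithms are known when $\alpha$ is small and when it is a sufficiently large constant. We give one for every $\alpha$ other than the single value $\alpha_*=5.729\ldots$ at which frozen variables appear. In particular, planted 3-SAT is easy around the satisfiability threshold of the unplanted model. Along the way, we show that belief propagation for this model has a unique distributional fixed point at every density, and that a local algorithm can reproduce the local statistics of the planted solution.

## 1. Introduction

### 1.1. Sparse planted formulas

The simplest way to generate a satisfiable 3-CNF formula is to choose an assignment and then draw random clauses that it satisfies. This is the planted 3-SAT model, a basic test case in average-case complexity. Its parameter is the density $\alpha$, the ratio of clauses to variables. The task is to find some satisfying assignment.

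Early work dealt with dense formulas, for which greedy methods succeed [KP92]. Once $\alpha$ is a large multiple of $\log n$, a majority vote at each variable recovers the planted assignment. Flaxman [Fla08], building on the coloring algorithm of Alon and Kahale [AK97], reached every sufficiently large constant density. In the same regime, Krivelevich and Vilenchik [KV06] obtained expected polynomial time, and Feige, Mossel and Vilenchik [FMV13] proved that warning propagation succeeds. At small densities, simple rules such as the unit clause heuristic apply (see [AJM05]).

The densities in between have remained open. They include the neighborhood of $4.27$, where unplanted formulas appear to become unsatisfiable and where one would naturally look for hard instances. The arguments for large density determine almost all of the variables and leave a formula with small components. At moderate density, a typical variable is not determined at all. Experiments and physical heuristics nevertheless suggest that the model is easy, unlike variants designed to hide the solution [B+02, FPV18].

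### 1.2. Our results: No hard phase

Let
$$\alpha_*=\frac73\min_{0<x<1}\frac{-\log(1-x)}{x^2}=5.729\ldots.$$

**Theorem 1.1.** *For every fixed $\alpha>0$ other than $\alpha_*$, there is a randomized polynomial time algorithm that finds a satisfying assignment of a planted 3-CNF formula of density $\alpha$, with probability tending to one.*

At $\alpha=\alpha_*$ we prove less: for each $\eta>0$, we can satisfy all but $\eta n$ clauses. Our algorithm contains a finite table that depends on $\alpha$, and we do not bound its size.

The proof begins with a result on trees: revealing the planted values far from the root does not help in estimating the root. Mossel, Neeman and Sly [MNS16] proved a statement of this kind for the Ising model at high signal-to-noise ratio. They compared two runs of belief propagation, whose difference is damped by the square root of the likelihood ratio of the other branches. We use this mechanism in the form given to it by Abbe, Cornacchia, Gu and Polyanskiy [ACGP21]. Yu and Polyanskiy [YP24] later covered all parameters for the Ising model. For 3-SAT, we cover all parameters by means of a new inequality, whose proof includes a small numerical table.

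Decay of this kind is known to make a local sampler accurate to $o(n)$ in relative entropy; see Huang, Li and Montanari [HLM26]. Such a bound does not say that the sampler's output satisfies the formula. We instead develop the construction of factors of i.i.d. due to Nam, Sly and Zhang [NSZ22], and then remove the remaining errors combinatorially. The sharp factor of i.i.d. threshold for the Ising model was recently obtained in [OAI26], and sampling for unplanted $k$-SAT is studied in [S26]. We do not use those two results.

### 1.3. The three problems

Our argument passes through three problems.

- In the *tree problem*, we estimate the root of a random tree formula, with or without the values at a distant boundary.
- In the *local sampling problem*, we seek an assignment that looks locally like the planted one. It may violate a small fraction of the clauses.
- In the *repair problem*, we turn such an assignment into a solution.

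The contraction that solves the first problem also solves the second. The local statistics supplied by the second provide the flexibility needed for the third.

## 2. Definitions and main results

### 2.1. The planted model

Throughout, $\gamma=3\alpha/7$ and $p=2\gamma/n^2$.

**Definition 2.1 (Planted 3-SAT).** Choose $\sigma\in\{\pm1\}^n$ uniformly. The formula $\Phi$ contains each of the $7\binom n3$ clauses satisfied by $\sigma$ independently with probability $p$.

We identify a formula with its factor graph, whose edges join clauses to their variables and carry the signs of the literals. Depths and radii count the clauses traversed.

### 2.2. The tree model

We will also need a version in which a few clauses may be violated. Let $0\le\varepsilon\le10^{-12}$ and $\lambda=4\gamma/(1-\varepsilon)$.

**Definition 2.2 (Planted tree).** The root $\rho$ has a uniform spin $\sigma_\rho$. Each variable has a Poisson collection of child clauses, each containing that variable and two new ones. Each choice of the three signs and the two new spins has intensity $\lambda/16$ if the clause is satisfied, and $\varepsilon\lambda/16$ otherwise. We write $\mathcal T$ for the resulting formula, without its spins.

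For $\varepsilon=0$, the pair $(\mathcal T,\sigma)$ is the local limit in probability of $(\Phi,\sigma)$. For $\varepsilon>0$, it is the local limit after each possible clause has been added to $\Phi$ with probability $\varepsilon p/(1-\varepsilon)$. In particular, it is unimodular.

Let $Y_v(t)$ be $t\sigma_v$ plus a standard Brownian motion, independent for each variable $v$.

**Theorem 2.3 (Boundary irrelevance).** *For all $\alpha>0$ and $t\ge0$, as $k\to\infty$,*
$$\mathbb E[\sigma_\rho\mid\mathcal T,Y(t),\text{ spins at depth }k]\to\mathbb E[\sigma_\rho\mid\mathcal T,Y(t)]\quad\text{in }L^2.$$

### 2.3. Local sampling

**Theorem 2.4 (Local sampling).** *For all $\alpha,r,\eta>0$, there is a randomized polynomial time algorithm that computes from $\Phi$ an assignment $\tau$ with the following property. With probability tending to one, the empirical law of the radius $r$ neighborhoods in $(\Phi,\tau)$ is within $\eta$, in total variation, of the law of the root's neighborhood in $(\mathcal T,\sigma)$ with $\varepsilon=0$.*

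Since degrees are uniformly integrable, this proves our claim about $\alpha=\alpha_*$.

### 2.4. Frozen variables

A variable *supports* a clause if its literal is the only one in the clause that is true under $\sigma$. It is *supported in* a set $S$ if it supports a clause whose other two variables lie in $S$.

**Definition 2.5 (Frozen variables and stable sets).** Let $\mathcal C_0$ be the set of all variables, and let $\mathcal C_{k+1}$ be the set of those supported in $\mathcal C_k$. The variables in $\mathcal C_\infty=\bigcap_k\mathcal C_k$ are *frozen*. A set $S$ is *self-supporting* if all its members are supported in $S$. It is *stable* if, in addition, no other variable is supported in $S$.

These notions are familiar from the study of freezing [MR13]. Every self-supporting set lies in $\mathcal C_\infty$.

On the tree with $\varepsilon=0$, a variable supports $\mathrm{Pois}(\gamma)$ child clauses. Hence the probability $f$ that the root is frozen is the largest fixed point of $\varphi(x)=1-e^{-\gamma x^2}$. If $\alpha<\alpha_*$ then $f=0$. If $\alpha>\alpha_*$ then $f>0$, and the strict convexity of $-x^{-2}\log(1-x)$ shows that this fixed point is simple. Thus
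$$\varphi'(f)=2\gamma f(1-f)<1\qquad(\alpha\neq\alpha_*).\tag{2.1}$$
The failure of (2.1) is our reason for excluding $\alpha_*$.

**Theorem 2.6 (Recovery of a stable set).** *Let $\alpha\ne\alpha_*$. There is a polynomial time algorithm that, with probability tending to one, outputs a stable set $S$ of size $(f+o(1))n$ together with the restriction $\sigma_S$.*

### 2.5. Algorithm outline

We first compute $S$ and substitute $\sigma_S$ into $\Phi$. Since $S$ is stable, what remains is a formula $\Psi$ with clauses of sizes two and three. Next, we compute $\tau$. Almost every variable of $\Psi$ can be flipped in $\tau$ by a bounded rearrangement. We enlarge the set of exceptions to a sparse subgraph whose surroundings are disjoint trees. Finally, we solve the clauses inside this subgraph, and use the rearrangements to satisfy the clauses on its boundary.

We write $\bar u=1-u$, and "a.a.s." for "with probability tending to one." Constants $C,c>0$ may depend on $\alpha$ and $\varepsilon$, and may change from line to line.

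## 3. Boundary irrelevance on trees

### 3.1. The recursion

A symmetric observation of a uniform spin is described by the law $\mu$ of the posterior probability $U$ that a given literal is false. This law is invariant under $U\mapsto\bar U$, as are all laws in this section.

Write $\mu\preceq\mu'$ for the convex order. By Blackwell's theorem, this means that the first observation can be simulated from the second. Define
$$z(u)=2\sqrt{u\bar u},\qquad Z(\mu)=\mathbb E z(U),\qquad d(\mu,\mu')=|Z(\mu)-Z(\mu')|.$$
Since $z$ is strictly concave, $Z$ is decreasing, and comparable laws with $d=0$ are equal.

Let $Q_t\mu$ describe the following observation of $\sigma_\rho$: we see $Y_\rho(t)$, the root's clauses, and an independent observation of type $\mu$ of each child variable. Then $Q_t\mu$ is increasing in both $t$ and $\mu$. Put
$$g(w)=(1-\sqrt{1-w})^2,\qquad\Gamma_\varepsilon(\mu)=\mathbb E g((1-\varepsilon)UU'),$$
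where $U,U'$ are independent with law $\mu$.

Consider the clauses containing a given literal of the root. Their pairs of posteriors form a Poisson process. Its intensity is $\lambda\,\mu\otimes\mu$ if the literal is true, and $\lambda(1-(1-\varepsilon)uu')\,\mu\otimes\mu$ if it is false.

Now $Z$ is the Hellinger affinity between the two conditional laws of an observation, so it multiplies over conditionally independent observations. For Poisson processes with intensities $a,b$, this affinity is $\exp(-\frac12\int(\sqrt a-\sqrt b)^2)$. Therefore
$$Z(Q_t\mu)=\exp\big(-t/2-\lambda\Gamma_\varepsilon(\mu)\big).\tag{3.1}$$

### 3.2. Two inequalities

The ratio of $\partial_u^2g(uv)$ to $-z''(u)$ is
$$k(u,v)=v^2\Big(\frac{u\bar u}{1-uv}\Big)^{3/2}.$$
We bound it using three fixed functions. Let $\nu(v)=v^2(2-v)^{-3/2}$, $r(v)=v/(2-v)$, and
$$J_i(v)=2^{-3/2}\big(\nu(v)r(v)^{2i}+\nu(\bar v)r(\bar v)^{2i}\big),\qquad i=0,1.$$
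Set
$$F_1=J_0,\qquad F_2=0.343J_0+0.856J_1,\qquad F_3=0.503(1-z),$$
and $K(\mu)=\max_i\mathbb EF_i(U)\le1$.

The functions $J_0,J_1$ are smooth on $[0,1]$, and are power series in $(2v-1)^2$ with nonnegative coefficients. Hence $0\le F_i''\le-Cz''$, and
$$0\le K(\mu')-K(\mu)\le Cd(\mu,\mu')\qquad\text{if }\mu\preceq\mu'.\tag{3.2}$$

The next two lemmas do not involve $\alpha$. We postpone their proofs to the Appendix.

**Lemma 3.1.** *For every $\mu$ and $u\in(0,1)$, $\ \mathbb E[k(u,U)+k(\bar u,U)]\le K(\mu)$.*

**Lemma 3.2.** *For every $\mu$, $\ K(\mu)\,Z(\mu)\log(1/Z(\mu))\le0.999\,\Gamma_0(\mu)$.*

We have $\Gamma_0\ge g(1/4)>0.017$ by Jensen's inequality, and $\Gamma_\varepsilon\ge\Gamma_0-2\sqrt\varepsilon$. At a fixed point of $Q_t$, (3.1) gives $\lambda\Gamma_\varepsilon\le\log(1/Z)$. So Lemma 3.2 implies
$$\lambda Z(\mu)K(\mu)\le0.9995\qquad\text{whenever }Q_t\mu=\mu.\tag{3.3}$$

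### 3.3. Contraction

**Lemma 3.3.** *If $\mu\preceq\mu'$ then $d(Q_t\mu,Q_t\mu')\le\lambda Z(Q_t\mu)K(\mu')\,d(\mu,\mu')$.*

*Proof.* Let $q_\mu(u)=\frac12\mathbb E[g((1-\varepsilon)uU)+g((1-\varepsilon)\bar uU)]$. Since $k$ increases in its second argument, Lemma 3.1 shows that $q_\mu+K(\mu)z/2$ is concave. The same holds for $\mu'$, and so
$$\Gamma_\varepsilon(\mu')-\Gamma_\varepsilon(\mu)=\int(q_\mu+q_{\mu'})\,d(\mu'-\mu)\le K(\mu')d(\mu,\mu').$$
Now apply (3.1) and $1-e^{-x}\le x$. ∎

In particular, the limit of a monotone orbit of $Q_t$ is a fixed point. The orbits started from the trivial and the perfect observations converge to the smallest and the largest fixed points.

By (3.2), (3.3) and Lemma 3.3, there are $\theta<1$ and $\eta_0>0$, independent of $t$, with the following property. If $Q_t\mu=\mu$, and $\mu'$ is comparable with $\mu$ and has $d(\mu,\mu')\le\eta_0$, then
$$d(Q_t\mu',\mu)\le\theta\,d(\mu',\mu),\qquad\lambda Z(\mu)K(\mu')\le\theta.\tag{3.4}$$
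When $\mu'\preceq\mu$, we use here that $Z(Q_t\mu')\le Z(\mu)+\lambda\eta_0$.

**Proposition 3.4.** *Each $Q_t$ has a unique fixed point $\mu_t$. It increases with $t$, and $d(\mu_t,\mu_{t'})\le\eta_0/2$ whenever $|t-t'|\le\delta_0:=(1-\theta)\eta_0$.*

*Proof.* Let $Q_t\mu=\mu$ and $|t-t'|\le\delta_0$. The orbit $\mu^k=Q_{t'}^k\mu$ is monotone. By (3.1), (3.4) and induction,
$$d(\mu^{k+1},\mu)\le\delta_0/2+\theta\,d(\mu^k,\mu)\le\eta_0/2.$$
Thus every fixed point of $Q_t$ is within $\eta_0/2$ of a fixed point of $Q_{t'}$.

If $Q_{t'}$ has only one fixed point, the smallest and largest fixed points of $Q_t$ are therefore within $\eta_0$ of each other. By (3.4), they coincide. Lemma 3.3 gives uniqueness when $\lambda e^{-t/2}<1$, and we descend from there in steps of $\delta_0$. Monotonicity in $t$ is inherited from $Q_t$. ∎

*Proof of Theorem 2.3.* The posterior laws on the left converge to the largest fixed point. The posterior on the right has the smallest fixed point as its law. Hence the second moments converge. Since the right side is a conditional expectation of the left, this gives convergence in $L^2$. ∎

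## 4. Local sampling

In this section $\varepsilon>0$. Let $\mathcal F_t$ be generated by $\mathcal T$ and by $Y$ up to time $t$. Define
$$B_v(t)=Y_v(t)-\int_0^t\mathbb E[\sigma_v\mid\mathcal F_s]\,ds.$$
By Lévy's characterization, these are independent standard Brownian motions given $\mathcal T$.

**Proposition 4.1.** *The spin $\sigma_\rho$ is almost surely a function of the rooted marked tree $(\mathcal T,B)$.*

The use of this process, and the expansion in chains of covariances below, come from [NSZ22]. We control the chains by (3.4), and advance in short time steps.

Fix $t_0\ge0$, $\delta\le\delta_0$ and $R$. For $t\in[t_0,t_0+\delta]$, let $\mathcal F_t^R$ be generated by $\mathcal F_{t_0}$ and the paths $Y_v$ up to time $t$ for $v$ of depth $|v|\le R$. Put
$$\Sigma_{uv}(t)=\mathrm{Cov}(\sigma_u,\sigma_v\mid\mathcal F^R_t).$$
The part of this information that lies in the subtree of a variable is an observation of its spin, with law between $\mu_{t_0}$ and $\mu_{t_0+\delta}$. All bounds below are uniform in $t_0,\delta,R$.

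### 4.1. Correlation along a path

Consider a descending path of variables $x_0,\dots,x_\ell$. Let $U_i$ be the posterior probability that the third literal of its $i$th clause is false, given that variable's subtree. For $0<i<\ell$, let $p_i$ be the posterior of $x_i$ given its subtree with the continuation of the path removed.

Let $A_i$ be the $2\times2$ matrix, indexed by the spins of $x_{i-1}$ and $x_i$, whose entry is $1-(1-\varepsilon)U_i$ when both of their literals are false, and $1$ otherwise. Put $D_i=\mathrm{diag}(2p_i)$ and
$$M=(\lambda/2)^\ell A_1D_1A_2\cdots D_{\ell-1}A_\ell.$$

Write $\mathbb E_0$ for expectation when the $U_i$ and $p_i$ are independent with their unconditional laws. For given signs along the path and given $\sigma_{x_0}$, the entry $M(\sigma_{x_0},\sigma_{x_\ell})$ is the intensity of such paths relative to $\mathbb E_0$. Indeed, each step contributes $\lambda/16$, two choices of the continuing child, and four choices of sign and spin for the other child.

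The posterior of the two endpoints is proportional to $M$ times a function of each endpoint. Their correlation is therefore at most
$$\chi_t=\min\{1,|\det M|/M_{\min}^2\}$$
in absolute value, where $M_{\min}$ is the smallest entry.

**Lemma 4.2.** *Given $\sigma_{x_0}$, the expected sum of $\chi_t^2$ over descending paths of length $\ell$ from $x_0$ is at most $C\theta^\ell$.*

*Proof.* For a matrix with row sums $a,b$, let $N(M)=(\det M)^2/(ab)^{3/2}$. The entries of our $M$ are within a factor $\varepsilon^{-2}$ of each other, so $M_{\max}\chi_t^2\le CN(M)$.

Left multiplication by $D_i$ multiplies $N$ by $z(p_i(+))$. Left multiplication by $A_i$ multiplies it by $k(u,(1-\varepsilon)U_i)$, where $u$ is $a/(a+b)$ or $b/(a+b)$ according to the sign of $x_i$.

Sum over the four sign choices at each step, starting from the top, and apply Lemma 3.1. Since $N(I)=1$,
$$\sum_{\rm signs}\mathbb E_0N(M)\le\big(\lambda K(\mu_{t_0+\delta})\big)^\ell Z(\mu_{t_0})^{\ell-1}\le\lambda\theta^{\ell-1},$$
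by (3.4) and Proposition 3.4. ∎

### 4.2. Chains of covariances

Fix $\beta>1$ with $\beta\theta<1$.

**Lemma 4.3.** *There is $C_1$ such that, for all $k\ge1$ and $t_1,\dots,t_k\in[t_0,t_0+\delta]$,*
$$\mathbb E\sum_{v_1,\dots,v_{k-1}}\beta^{\max_i|v_i|}\prod_{i=1}^k|\Sigma_{v_{i-1}v_i}(t_i)|\le C_1^k\,k!,\qquad v_0=v_k=\rho.$$

*Proof.* We count as in the tree-graph bounds of percolation theory [AN84]. Take the subtree spanned by the $v_i$. Call a clause a *fork* if both of its children belong to this subtree. The *nodes* are the $v_i$, the variables at which the subtree branches, and the variables of forks. The subtree consists of forks and of descending *segments* between nodes.

Its *skeleton* records the plane tree of nodes and forks, and the positions of the $v_i$. A skeleton has $O(k)$ vertices, so there are at most $C^kk!$ skeletons.

The posterior spins along a path form a two-state Markov chain, so correlations multiply along it. The closed walk $v_0,\dots,v_k$ traverses each segment at least twice. Hence the product of covariances is at most
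$$\prod_{\rm segments}\chi_t\chi_{t'}\le\prod_{\rm segments}\tfrac12(\chi_t^2+\chi_{t'}^2),$$
where the two times for each segment are determined by the skeleton.

Apply the Mecke formula for Poisson processes to the sum over embeddings of a skeleton. Given the spins at the nodes, different segments involve disjoint, independent parts of the tree. The maximum depth is at most the number of forks plus the total length of the segments. Each fork therefore contributes a constant, and by Lemma 4.2 each segment contributes at most $C\sum_\ell(\beta\theta)^\ell$. The total for a skeleton is at most $C^k$. ∎

### 4.3. Recovering the spins from the noise

We use the following consequence of the Hermite expansion. Let $F$ be a functional of Brownian motion with square integrable Malliavin derivative $DF$. Let $\Pi$ be an orthogonal projection of finite rank on the space of deterministic integrands, and let $X$ be the corresponding standard Gaussian vector. The projection $P(X)$ of $F$ onto polynomials of degree at most $r$ in $X$ satisfies
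$$\mathbb E(F-P(X))^2\le\mathbb E\|(I-\Pi)DF\|^2+r^{-1}\mathbb E\|DF\|^2.\tag{4.1}$$
The first term accounts for Hermite products that involve a coordinate outside $X$, and the second for those of degree above $r$.

*Proof of Proposition 4.1.* Take $\delta\le\delta_0$ with $2C_1\delta<1$, and fix $t\in(t_0,t_0+\delta]$. We show that $F=Y_\rho(t)-Y_\rho(t_0)$ is determined by $\mathcal F_{t_0}$ and $B$.

Condition on $\mathcal F_{t_0}$. The vector $y(s)=(Y_v(s)-Y_v(t_0))_{|v|\le R}$ solves
$$dy=m(y)\,ds+dB^R.$$
Here $m(y)$ is the mean of the time $t_0$ posterior tilted by $e^{\langle y,\sigma\rangle}$, and $B^R$ is a Brownian motion for $\mathcal F^R$. The drift is smooth and Lipschitz, with Jacobian $\Sigma$. Thus $F$ is a functional of $B^R$, and
$$D_{w,s}F=\sum_{k\ge0}\int_{s<t_k<\dots<t_1<t}\big(\Sigma(t_1)\cdots\Sigma(t_k)\big)_{\rho w}\,dt_1\cdots dt_k,$$
with matrices restricted to depth $R$. Differentiation in $s$ appends a factor $-\Sigma(s)$.

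Squaring and summing over $w$ produces closed walks. Lemma 4.3 gives
$$\mathbb E\sum_w\beta^{|w|}\big[(D_{w,s}F)^2+(\partial_sD_{w,s}F)^2\big]\le C\sum_{k,l\ge0}\frac{(C_1\delta)^{k+l}(k+l+2)!}{k!\,l!}<\infty.$$

For $r\le R$, let $\Pi$ project onto integrands that vanish for $|w|>r$ and are constant on each of $r$ equal time intervals. By (4.1) and the Poincaré inequality on an interval,
$$\mathbb E\big(F-P_R(X^R)\big)^2\le C(\beta^{-r}+r^{-1}).$$
Here $X^R$ consists of the corresponding normalized increments of $B^R$. The polynomial $P_R$ has degree at most $r$ and $\mathcal F_{t_0}$-measurable coefficients. Its Hermite coefficients are bounded uniformly in $R$, since $\mathbb E[F^2\mid\mathcal F_{t_0}]\le C$.

Let $R\to\infty$. By martingale convergence, $X^R$ tends in probability to the vector $X$ of the same increments of $B$. Hence $P_R(X^R)-P_R(X)\to0$ in probability. Letting $r\to\infty$, we see that $F$ is a limit in probability of variables determined by $\mathcal F_{t_0}$ and $B$, as claimed.

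By unimodularity, the same conclusion holds at every variable. Induction over $t_0=0,\delta,2\delta,\dots$ shows that $Y$ is a function of $(\mathcal T,B)$. Finally, $\sigma_\rho=\lim_tY_\rho(t)/t$. ∎

*Proof of Theorem 2.4.* Add random clauses to $\Phi$ as in Section 2.2; this does not require knowing $\sigma$. For small $\varepsilon$, it changes an arbitrarily small fraction of the radius $r$ neighborhoods.

The function in Proposition 4.1 can be approximated in probability by a finite table that reads a neighborhood of bounded radius and size, and finitely many independent random bits at each variable. Apply this table at every variable of the enlarged formula, using a default value for unlisted neighborhoods. For a sufficiently accurate table, local convergence gives the result. ∎

## 5. Recovering the frozen variables

From now on, $\varepsilon=0$ and $\alpha\ne\alpha_*$.

### 5.1. Frozen variables on the tree

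A *move* is a finite set of variables built as follows. Include the root. For each child clause supported by an included variable, include one of its unfrozen children. Flipping a move preserves satisfaction.

If $\rho\notin\mathcal C_k$ then a move exists: choose children outside $\mathcal C_{k-1}$, then outside $\mathcal C_{k-2}$, and so on. Note that a child in a supported clause has a false literal there, so whether it is frozen depends only on its own subtree.

**Lemma 5.1.** *Almost surely, $\rho$ is frozen if and only if $\mathbb P(\sigma_\rho=+\mid\mathcal T)\in\{0,1\}$.*

*Proof.* A frozen root is determined by $\mathcal T$ and the spins at any given depth, so Theorem 2.3 gives one direction. For the other, given $\mathcal T$ and the spins outside a ball, the spins inside are uniform over the satisfying completions. If the ball contains a move, both values of the root have positive probability. ∎

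Let $\ell_R$ be the log posterior odds of the true value of the root, given the first $R$ levels of $\mathcal T$.

**Lemma 5.2.** *If $\alpha>\alpha_*$ and $R=\lceil(\log\log n)^2\rceil$, then $\mathbb P(\rho\text{ frozen},\ \ell_R<2\log n)\to0$.*

*Proof.* Take $\eta>0$ so small that $\varphi'\le\vartheta<1$ on $[f-\eta,f]$. We claim that there is $L$ such that, for all large $h$ and all $R$,
$$\mathbb P(\text{frozen},\ \ell_R\ge h)\ge f-\eta\ \Longrightarrow\ \mathbb P(\text{frozen},\ \ell_{R+L}\ge3h/2)\ge f-\eta.\tag{5.1}$$

Follow supported clauses for $L$ levels. Give a variable at depth $L$ weight one if the event on the left holds in its subtree, and weight zero otherwise. The weight of an earlier variable is the sum, over the clauses it supports, of the smaller weight of the two children. A variable of positive weight is frozen.

Let $a_j$ and $b_j$ be the probabilities of weight at least one and at least two, after $j$ levels. Then $a_{j+1}=\varphi(a_j)\uparrow f$, and
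$$a_{j+1}-b_{j+1}=\gamma(a_j^2-b_j^2)e^{-\gamma a_j^2}\le\vartheta(a_j-b_j).$$
Choose $L$, depending only on $\eta$ and $\alpha$, so that $b_L\ge f-\eta/2$.

A clause in which a variable's literal is true makes a nonnegative contribution to that variable's log odds. A supported clause contributes at least the smaller of its children's log odds, minus $\log2$. The clauses in which the literal is false contribute $-\Xi$ in total, where the Poisson intensities of Section 3.1 give $\mathbb Ee^\Xi\le e^{\lambda/4}$.

Consequently, $\ell_{R+L}$ is at least $h$ times the root's weight, minus an error that is tight uniformly in $R$ and $h$. For large $h$, this error exceeds $h/2$ with probability at most $\eta/2$. This proves (5.1).

By Lemma 5.1, the hypothesis of (5.1) holds for any fixed $h$ and all large $R$. Iterating gives $\mathbb P(\text{frozen},\ \ell_R\ge e^{cR})\ge f-\eta$ for large $R$, with $c=c(\eta)>0$. Since $\eta$ is arbitrary, the lemma follows. ∎

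### 5.2. Finding a stable set

Let $p_k=1-(1-p)^{\binom{k-1}2}$. This is the probability that a given member of a given $k$-set is supported in that set.

**Lemma 5.3.** *Let $\alpha>\alpha_*$. For every $\delta>0$ there is $\eta>0$ such that, a.a.s., the complement of every set $X$ of at most $\eta n$ variables contains a self-supporting set of size at least $(f-\delta)n$.*

*Proof.* We use a binomial representation like that for bootstrap percolation [JLTV12]. We may assume that $x=f-\delta$ satisfies $\varphi(x)>x$. Fix $X$. Starting from its complement, repeatedly delete the first variable that is not supported in the current set. At each step, reveal only which variables are supported.

Different variables support disjoint collections of clauses. So when the size drops from $k$ to $k-1$, each supported variable remains supported independently with probability $p_{k-1}/p_k$. If we continue this death process after the deletions stop, its value at size $k$ is $\mathrm{Binom}(n-|X|,p_k)$.

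The deletions can reach $k=\lceil xn\rceil$ only if this value is at most $k$. Since $p_k\to\varphi(x)>x$, that event has probability at most $e^{-c(\delta)n}$ for all small $\eta$. A union bound over $X$ finishes the proof. ∎

*Proof of Theorem 2.6.* For $\alpha<\alpha_*$, take $S=\varnothing$. Otherwise, explore the neighborhood of each variable to the radius $R$ of Lemma 5.2. If it is a tree, compute the variable's marginal under the uniform law on its solutions.

This marginal is the exact posterior given the exploration, because every triple of variables has seven allowed clauses whatever $\sigma$ is. Let $A$ consist of the variables whose log odds have absolute value at least $2\log n$. With probability at least $1-1/n$, all their predicted values are correct.

A neighborhood has expected size $n^{o(1)}$, so it couples with the tree with probability $1-o(1)$. Approximating $\mathcal C_\infty$ from above by $\mathcal C_k$, and using Lemma 5.2, we obtain a.a.s.
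$$|\mathcal C_\infty|\le(f+o(1))n,\qquad|\mathcal C_\infty\setminus A|=o(n).$$
Lemma 5.3, with $X=\mathcal C_\infty\setminus A$, now shows that $A$ contains a self-supporting set of size $(f-o(1))n$.

Knowing $\sigma_A$, we find the largest such subset by successive deletions. We then apply unit propagation. Each added variable is supported in the preceding set, so the final set is stable and lies in $\mathcal C_\infty$. ∎

## 6. From approximate solutions to solutions

Recall that $\Psi$ is the formula left after substituting $\sigma_S$. Its long chains of implications will be handled by measuring paths in the following way.

**Definition 6.1 (Breaks).** An interior vertex of a path in $\Psi$ is a *break* if it is a 3-clause, or if it is a variable at which the two edges of the path have the same sign.

### 6.1. Sparsity

A *$b$-subdivision of size $(v,e)$* is a subgraph consisting of $v$ branch vertices and $e$ internally disjoint paths joining them, possibly closed, each with at most $b$ breaks. We require that branch vertices are variables or 3-clauses, and that every clause in the subgraph has degree at least two in it.

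**Lemma 6.2.** *There is $C_0=C_0(\alpha)$ such that, for every fixed $b$, the following holds a.a.s. The formula $\Psi$ has at most $n^2$ paths with at most $b$ breaks, and it has no $b$-subdivision with*
$$1\le e-v\le C_0^{-(b+1)}n,\qquad v\le5(e-v).$$

*Proof.* Condition on $\sigma$. First fix a deterministic $S$ with $|S|/n$ close to $f$, and form $\Psi$ from the clauses with at most one variable in $S$. Let $N=n-|S|$. Each 2-clause satisfied by $\sigma$ has expected multiplicity $|S|p\le\vartheta/N$, where $\vartheta<1$ by (2.1).

Along an unbroken run of 2-clauses, consecutive literals of the same variable have opposite truth values, and no clause has two false literals. Once a clause ends with a true literal, all later clauses must do so. A run of length $\ell$ therefore has at most $\ell+2$ truth patterns, and the sum $\sum_\ell(\ell+2)\vartheta^\ell$ is finite.

In counting embeddings of a subgraph, a variable contributes a factor $N$. A 2-clause with a given pattern contributes $\vartheta/N$, and a 3-clause of degree $d$ contributes at most $CN^{1-d}$. Thus a given multigraph on $v$ labeled branch vertices has at most $C^{(b+1)e}N^{v-e}$ embeddings as a $b$-subdivision, in expectation.

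For $e\ge v$, there are at most $(Cv)^e$ such multigraphs, and each subdivision has $v!$ labelings. Writing $j=e-v$ and using $e\le6j$, the expected number of forbidden subdivisions is at most
$$\sum_{1\le j\le C_0^{-(b+1)}n}\big(C^{b+1}j/N\big)^j=O(1/n)$$
for large $C_0$. The same count gives $O(n)$ paths with at most $b$ breaks in expectation. So the conclusion fails with probability $O(1/n)$ for fixed $S$. This finishes the case $f=0$.

For $f>0$, stability of $S$ depends only on clauses with at least two variables in $S$. It is therefore independent of the formula just considered. For $k/n$ near $f$, the expected number of stable $k$-sets is
$$\binom nkp_k^k(1-p_{k+1})^{n-k}\le\mathbb P(\mathrm{Binom}(n,p_k)=k)\le Cn^{-1/2}.$$
Summing over $k$, the probability that the conclusion fails for some stable set of such a size is $O(n^{-1/2})$. ∎

### 6.2. Most variables can be flipped

Fix integers $T,L$. Write $\tau^X$ for $\tau$ with the variables of $X$ flipped.

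**Definition 6.3 (Good variables).** A variable $w$ of $\Psi$ is *good* if, for every clause $a$ of $\Psi$ containing $w$, the assignment $\tau$ satisfies $a$ and there is a set $X\ni w$ of at most $L$ variables such that:

1. every member of $X$ is joined to $w$ by a path in $\Psi-a$ that has at most $T$ breaks and whose variables lie in $X$;
2. both $\tau$ and $\tau^X$ satisfy every clause of $\Psi-a$ that meets $X$.

The other variables of $\Psi$ are *bad*.

Put $b=2T+9$ and $k_0=\lfloor C_0^{-(b+1)}n/2\rfloor$. Increasing $C_0$ if necessary, we may assume that $k_0\le n-|S|$.

**Lemma 6.4.** *We can choose $T$, $L$ and the parameters in Theorem 2.4 so that a.a.s. at most $k_0$ variables are bad.*

*Proof.* Consider first the tree, with $S=\mathcal C_\infty$ and $\tau=\sigma$. Let $q_T$ be the probability that the root is unfrozen and has no move with at most $T$ breaks on each branch. Then $q_T\to0$, since an unfrozen root has a move.

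A branch of a move enters a variable through a false literal and leaves through a true one. Its only breaks are therefore clauses with two unfrozen children.

On the event defining $q_T$, the root supports no clause with two frozen children. That has probability $1-f$. In addition, it supports a clause of one of two other types: either one child is frozen and the other fails with budget $T$, or both children are unfrozen and fail with budget $T-1$. By Poisson thinning,
$$q_T\le(1-f)\gamma\,(2fq_T+q_{T-1}^2).$$
Now (2.1) gives $q_T\le Cq_{T-1}^2$, and so $q_T\le\exp(-c2^T)$ for large $T$.

A move, with its branch through $a$ omitted, is a set $X$ as in Definition 6.3. We can thus fix $T$, and then $L$, so that the root is bad with probability less than $C_0^{-(b+1)}/4$.

It remains to transfer this bound. By Lemma 5.1, the frozen set and its values are functions of $\mathcal T$ alone. They can be approximated arbitrarily well in probability by a partial assignment $\hat\pi$ that is a function of bounded radius of the formula.

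In $\Phi$, we have $S\subseteq\mathcal C_k$ for every $k$, and $|S|=(f+o(1))n$. So $\hat\pi$ also approximates $(S,\sigma_S)$ at all but an arbitrarily small fraction of the variables.

Badness is a local property of the formula, the partial assignment and $\tau$, and neighborhood sizes are uniformly integrable. Substituting $\hat\pi$ therefore changes its frequency arbitrarily little, both in $\Phi$ and on the tree. After this substitution it is a local property of $(\Phi,\tau)$, to which Theorem 2.4 applies. ∎

### 6.3. Isolating the bad variables

The rest of the argument is deterministic. Assume the conclusions of Lemmas 6.2 and 6.4.

An *ear* of a subgraph $H$ is a walk with at most $b$ breaks that starts in $H$ and ends at its first return to $H$ or to one of its own earlier vertices. It may not use an edge of $H$, or use any edge twice.

Start with $H$ consisting of $k_0$ variables, including all bad ones, and no edges. Add ears for as long as possible. Lemma 6.2 allows us to search for them in polynomial time.

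Each ear increases the number of edges minus the number of vertices by one, and creates at most two branch vertices. After $2k_0$ ears, we would have a $b$-subdivision with $e-v=k_0$ and $v\le5k_0$. Hence the process stops earlier, and the final $H$ has cycle rank less than $2k_0$.

Since it has no ears, $H$ is an induced subgraph, and it contains every clause with two variables in $H$. Call a path *outward* if its first vertex is its only vertex in $H$ and it has at most $T+4$ breaks. Then
$$\text{distinct outward paths have distinct endpoints.}\tag{6.1}$$
Otherwise, discard the common final portion of two such paths. Follow one forward, and then the other backward until it meets $H$ or the first path. This is an ear with at most $2(T+4)+1=b$ breaks.

**Lemma 6.5.** *The clauses with all their variables in $H$ can be satisfied in polynomial time.*

*Proof.* Eliminate pure literals from this subformula. In the remaining factor graph, every vertex has degree at least two, and no vertex of degree two is a break.

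Suppose that some vertex has degree at least three. The components containing such vertices form a $0$-subdivision with $e\ge3v/2$. Its value of $e-v$ is at most the cycle rank of $H$, which contradicts Lemma 6.2.

So only disjoint cycles of 2-clauses remain. Orient each cycle, and satisfy each clause using the variable that follows it. ∎

### 6.4. Putting it together

Call a clause a *port* if it has variables both inside and outside $H$.

**Algorithm 1.**

1. Compute $S$, $\sigma_S$ and $\Psi$ by Theorem 2.6.
2. Compute $\tau$ by Theorem 2.4, with the parameters of Lemma 6.4.
3. Find the bad variables and construct $H$.
4. Assign the variables in $H$ by Lemma 6.5.
5. For each port $a$, choose a variable $w_a$ of $a$ outside $H$. It is good; let $X_a$ be the set from Definition 6.3. If $w_a$'s literal in $a$ is false under $\tau$, flip $X_a$.
6. Output the resulting assignment, together with $\sigma_S$.

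*Proof of Theorem 1.1.* Every step takes polynomial time, since $L$ is constant. We check that the output satisfies $\Psi$.

For a port $a$, let its *region* consist of $X_a$, the clauses other than $a$ that meet $X_a$, and the variables of those clauses. Every vertex of the region is joined to $w_a$ by a path that avoids $a$ and has at most $T+2$ breaks. Prefix this path by $a$ and, if $a\notin H$, by the variable of $a$ in $H$.

The resulting path has at most $T+4$ breaks. It cannot return to $H$, since there are no ears, so it is outward. By (6.1), the regions are disjoint from each other, and they are disjoint from $H$. They also contain no ports, because a port is either in $H$ or the endpoint of an outward path with one edge.

There are now four kinds of clauses.

- A clause with all its variables in $H$ is satisfied by step 4.
- A port $a$ is satisfied by $w_a$.
- A clause in the region of $a$ is evaluated under $\tau$ or $\tau^{X_a}$, and both satisfy it.
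- Any other clause has only good variables, none of which has changed, so $\tau$ satisfies it.

Thus the output satisfies $\Psi$, and hence $\Phi$. ∎

## Appendix: Bounds on the clause kernel

*Proof of Lemma 3.1.* Let $s=z(u)$, $r=r(v)$ and $y=\sqrt{1-r^2}$. Direct substitution gives
$$k(u,v)+k(\bar u,v)=\nu(v)\psi_s(r),\qquad\psi_s(r)=s^3P\big((1-s^2)r^2\big),$$
where
$$P(x)=2^{-3/2}\big[(1-\sqrt x)^{-3/2}+(1+\sqrt x)^{-3/2}\big]=\sum_{j\ge0}P_jx^j,\qquad P_j>0.$$
We have $\psi_s(0)=s^3/\sqrt2$ and $\psi_s(1)=h(s):=\sqrt{1+s}\,(1-s/2)$. Note that $h'(s)=-3s/(4\sqrt{1+s})$. Put
$$B=h(0.7)-0.343/\sqrt2=0.60495\ldots,$$
so that $\sqrt2B<0.856$.

**The case $s\ge0.7$.** Since $\psi_s$ is convex in $r^2$,
$$\mathbb E[\nu\psi_s]\le s^3\,\mathbb EJ_0+\big(\sqrt2h(s)-s^3\big)\mathbb EJ_1.$$
The function $h$ is convex in $s^3$. So the right side is at most a convex combination of its values at $s=1$ and $s=0.7$. These are at most $\mathbb EF_1$ and $\mathbb EF_2$.

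**The case $s<0.7$.** Write $s=0.7w$ and $E=1.006(1-w^3)$. We will prove
$$\psi_s(r)\le s^3/\sqrt2+w^3Br^2+E(1-y)1_{\{v\ge0.61\}}\tag{A.1}$$
and
$$\nu(v)(1-y)\le1-z(v)\qquad(v\ge0.61).\tag{A.2}$$
By the symmetry of $\mu$, they give $\mathbb E[\nu\psi_s]\le w^3\mathbb EF_2+(1-w^3)\mathbb EF_3$, as required.

For (A.2), use $1-y=(1-\sqrt{\bar v})^2/(1+\bar v)$ and $1-z=(\sqrt v-\sqrt{\bar v})^2$. After taking square roots, the claim becomes
$$\frac{1-(1-\bar v)(1+\bar v)^{-5/4}}{\bar v}\ge\frac1{(1+\sqrt v)(1-\sqrt{\bar v})}.$$
The left side decreases in $\bar v$, by convexity of $(1-\bar v)(1+\bar v)^{-5/4}$, and the right side increases. At $\bar v=0.39$ they are $1.527\ldots$ and $1.495\ldots$.

For (A.1), let $\tilde P(x)=(P(x)-P_0)/x$, an increasing function. If $v\le0.61$ then $r\le61/139$ and $\tilde P(r^2)<1.76<B/0.343$. This proves (A.1) for such $v$.

For the remaining $v$, observe that for $j\ge1$,
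$$\frac{P_{j+1}}{P_j}=\frac{(j+3/4)(j+5/4)}{(j+1/2)(j+1)}\ge\frac{j+21/16}{j}.$$
Indeed, after clearing denominators the difference is $(6j+5)(j-1)/32$. It follows that $(1-x)^{21/16}\tilde P(x)$ is increasing. By Bernoulli's inequality,
$$\psi_s(r)-\frac{s^3}{\sqrt2}\le\frac{Vr^2}{1+cy^2},\qquad V=h(s)-\frac{s^3}{\sqrt2},\qquad c=\frac{21(1-s^2)}{16s^2}.$$

Set $M=w^3B+E$ and $\Delta=M-V$. Since $r^2=(1-y)(1+y)$, it suffices to show that
$$(1+cy^2)(M+w^3By)-V(1+y)\ge0.$$
The left side is at least $\Delta-(E-\Delta)y+cMy^2$. So we need only prove
$$\Delta\ge0,\qquad(E-\Delta)_+^2\le4cM\Delta.\tag{A.3}$$

Write $1-h(s)=s^2a(s)$, where $a(s)=\frac34\int_0^1x(1+sx)^{-1/2}dx$. By Jensen's inequality, $-a'(s)\ge\frac18(1+3s/4)^{-3/2}>0.066$ for $s\le0.7$. Since $1-h(0.7)>0.1525$,
$$\Delta=0.006(1-w^3)+0.49w^2\big(a(s)-wa(0.7)\big)\ge0.006(1-w^3)+0.175w^2(1-w).$$
Consequently,
$$\Delta\ge0.193w^2(1-w),\qquad E-\Delta\le(1-w)(1+w+0.825w^2).$$
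Also $M\ge1.006(1-0.4w^3)$. Thus (A.3) follows from
$$2.08(1-0.49w^2)(1-0.4w^3)-(1-w)(1+w+0.825w^2)^2\ge0.$$
The left side equals
$$1.08-w-1.6692w^2+0.168w^3+0.969375w^4+1.088305w^5.$$
In the last two terms, factor out $w^2$ and bound $w^2$ and $w^3$ below by their tangents at $3/4$. The result is at least $1.08-w-3.14w^2+3.45w^3$. The minimum of this cubic on $[0,1]$ is attained at $w=0.7377\ldots$ and exceeds $0.018$. ∎

*Proof of Lemma 3.2.* Regard $F_i$ as a function of $z=z(u)\in[0,1]$, and define
$$G_v(z)=\frac{g(vu)+g(v\bar u)}2=2-\frac v2-\sqrt{2-v+\sqrt{4(1-v)+v^2z^2}}.$$
For each $i$, take weights $c_v$ and constants $A,\beta$ from the following table. Put $q=\sum_{v,v'}c_vc_{v'}g(vv')$.

| $i$ | $c_1$ | $c_{0.97}$ | $c_{0.85}$ | $c_{0.5}$ | $A$ | $\beta$ | upper bound on $q$ |
|---|---|---|---|---|---|---|---|
| 1 | 0.60 | 0 | 2.55 | 0 | 0.744 | 0.433 | 2.965 |
| 2 | 0.41 | 1.54 | 0 | 1.94 | 0.770 | 0.310 | 3.071 |
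| 3 | 1.30 | 0.35 | 0 | 2.42 | 0.792 | 0.237 | 3.163 |

In each row, $q\le0.999\cdot4A$. We claim that
$$D_i(z):=\sum_vc_vG_v(z)-A(e^{\beta-1}-\beta z)-F_i(z)\ge0\qquad(0\le z\le1).\tag{A.4}$$
Evaluating these closed forms gives the following lower bounds on $10^4D_i(z)$.

| $z$ | 0 | .1 | .2 | .3 | .4 | .5 | .6 | .7 | .8 | .9 | 1 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $i=1$ | 30 | 48 | 56 | 55 | 50 | 42 | 36 | 32 | 33 | 37 | 43 |
| $i=2$ | 44 | 57 | 44 | 32 | 41 | 73 | 117 | 155 | 165 | 129 | 30 |
| $i=3$ | 11 | 41 | 52 | 49 | 41 | 31 | 22 | 15 | 11 | 10 | 12 |

To pass between grid points, we bound second derivatives. The inner square root in $G_v$ is convex with slope between $0$ and $v$, so $G_v''\le v^2/4$.

The functions $J_0,J_1$ are increasing and convex in $m=1-z^2$. Their $m$-derivatives at $m=1$ are $7/(16\sqrt2)$ and $15/(16\sqrt2)$. Hence $-F_1''\le0.62$ and $-F_2''\le1.35$, while $F_3''=0$.

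It follows that $D_1'',D_2''\le2$ and $D_3''\le0.6$. A function with second derivative at most $\kappa$ lies at most $\kappa/800$ below its chord on an interval of length $0.1$. The possible losses are thus $25\cdot10^{-4}$ in the first two rows and $7.5\cdot10^{-4}$ in the third. This proves (A.4).

Finally, $g$ has a power series with nonnegative coefficients, so the kernel $g(uv)$ is positive semidefinite. The Cauchy–Schwarz inequality gives
$$\Big(\sum_vc_v\,\mathbb EG_v\Big)^2\le q\,\Gamma_0(\mu).$$
Since $Z\log(1/Z)\le e^{\beta-1}-\beta Z$, taking expectations in (A.4) yields
$$4A\,Z\log(1/Z)\,\mathbb EF_i\le\big(AZ\log(1/Z)+\mathbb EF_i\big)^2\le q\,\Gamma_0(\mu).$$
Divide by $4A$ and maximize over $i$. ∎
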